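\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{mathtools,amssymb,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ds}{\mathsf{d}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\eu}{\mathbf{e}_u}
\newcommand{\es}{\mathbf{e}_s}
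\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Mixing and enhanced dissipation by a steady flow]{Uniform-in-diffusivity exponential mixing and optimal enhanced dissipation by a smooth steady flow in every dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $d\ge3$ we construct a smooth, deterministic, time-independent, divergence-free velocity field on the $d$-dimensional torus that mixes all passive scalars exponentially fast, with constants independent of the molecular diffusivity $\kappa\in[0,1]$. The field has no zeros if $d\ge4$. Its dissipation time has the optimal order $|\log\kappa|$, and after that time solutions decay at a rate independent of $\kappa$. No such field exists for $d=2$. Outside a set of codimension two, the flow is a torus extension of a suspension of a linear hyperbolic surface map. The proof combines a Dolgopyat-type estimate that tolerates rough perturbations with an analysis of the diffusion near the exceptional set.
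\end{abstract}

\maketitle

\section{Introduction}

A passive scalar on $\T^d=(\R/2\pi\Z)^d$, carried by a divergence-free velocity field $u$ and diffusing with coefficient $\kappa\ge0$, solves
\begin{equation}\label{eq:ad}
\partial_t\rho+u\cdot\nabla\rho=\kappa\Delta\rho,\qquad\rho|_{t=0}=\rho_0.
\end{equation}
The mean is conserved and we take it to be zero. Lebesgue measure is normalised to have mass one. The energy identity and the Poincar\'e inequality give, for every $u$,
\begin{equation}\label{eq:poincare}
\|\rho(t)\|_{L^2}\le\ee^{-\kappa t}\|\rho_0\|_{L^2}.
\end{equation}
We are interested in decay at a rate that does not degenerate as $\kappa\to0$.

\subsection{Mixing}

The field $u$ is a \emph{universal exponential mixer} if, for $\kappa=0$ and all mean-free data, $\|\rho(t)\|_{H^{-s}}\le C\ee^{-\gamma t}\|\rho_0\|_{H^s}$. It mixes \emph{uniformly in the diffusivity} if the same constants work for all small $\kappa$.

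Deterministic time-periodic mixers of limited regularity were built in \cite{EZ} in every dimension, and in \cite{ELM}, with Lipschitz regularity, on $\T^2$. Smooth examples were first obtained using randomness \cite{BBPS,BCG,CIS}. Melzi \cite{Melzi} constructed, in every dimension, a smooth random time-dependent field that mixes uniformly in the diffusivity, with a random prefactor that depends on $\kappa$ and has uniformly bounded moments. Jiang and Zhang \cite{JZ} then found a smooth \emph{steady} exponential mixer on $\T^3$, and hence on $\T^d$ when $3$ divides $d$. Their theorem concerns $\kappa=0$, and their fields have zeros. They leave the other dimensions to future work.

We obtain uniformity in the diffusivity with a steady field, in all dimensions where this is possible. For steady $u$, let
\[
\dd X_t=u(X_t)\dd t+\sqrt{2\kappa}\dd W_t,\qquad P_t\psi(x):=\E[\psi(X_t)\mid X_0=x],
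\]
where $W$ is a Brownian motion. The solution of \eqref{eq:ad} is $\rho(t)=P_t^*\rho_0$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. There is a time-independent, divergence-free $u\in C^\infty(\T^d;\R^d)$, without zeros if $d\ge4$, with the following property. For every $s>0$ there are $C,\gamma>0$ such that
\begin{equation}\label{eq:main}
\left|\int_{\T^d}\varphi\,P_t\psi\dd x\right|\le C\ee^{-\gamma t}\|\varphi\|_{H^s}\|\psi\|_{H^s}
\end{equation}
for all $\kappa\in[0,1]$, all $t\ge0$ and all mean-free $\varphi,\psi\in H^s(\T^d)$.
\end{theorem}

By duality, this is equivalent to the following statement.

\begin{corollary}\label{cor:mix}
Mean-free solutions of \eqref{eq:ad} with this field satisfy $\|\rho(t)\|_{H^{-s}}\le C\ee^{-\gamma t}\|\rho_0\|_{H^s}$ for all $\kappa\in[0,1]$ and $t\ge0$.
\end{corollary}

The range of dimensions is sharp, because flows on surfaces have zero entropy \cite{Young}, whereas smooth exponentially mixing systems are Bernoulli \cite{DKRH}.

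\subsection{Enhanced dissipation}

Exponential mixing at $\kappa=0$ implies that the $L^2$ norm halves in time $O(|\log\kappa|^2)$ \cite{CDE,FI}. For Lipschitz fields this time cannot be smaller than order $|\log\kappa|$, see \cite{BBPS}. That order is attained by the random fields of \cite{BBPS,CIS,Melzi,ACF} and by the Lipschitz field of \cite{ELM}. We know of no earlier smooth steady or time-periodic field on a torus that attains it.

\begin{corollary}\label{cor:diss}
For the field constructed in Theorem \ref{thm:main} there are $C,\gamma>0$ such that, for all $\kappa\in(0,1]$ and all mean-free $\rho_0\in L^1$,
\begin{equation}\label{eq:diss}
\|\rho(t)\|_{L^\infty}\le C\ee^{-\gamma t}\|\rho_0\|_{L^1}\qquad\forall t\ge C(1+|\log\kappa|).
\end{equation}
Moreover, for every $\epsilon>0$ there are $C_\epsilon,\gamma_\epsilon>0$ such that $\|\rho(t)\|_{L^\infty}\le C_\epsilon\kappa^{-d/2-\epsilon}\ee^{-\gamma_\epsilon t}\|\rho_0\|_{L^1}$ for all $t\ge1$.
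\end{corollary}

\subsection{Discussion and organisation of the paper}

Corollaries \ref{cor:mix} and \ref{cor:diss} give the conclusions of \cite{Melzi} about \eqref{eq:ad}, for $d\ge3$, with no randomness or time dependence in the field and with one deterministic constant for all $\kappa$. The correlation bound in \cite{Melzi} is also stated for almost every Brownian path. Ours is averaged over the path, which is the form that enters \eqref{eq:ad}, and we make no pathwise claim.

The field is obtained by blowing up periodic orbits of a suspension flow, as in Fried \cite{Fried}, and collapsing the resulting tori along the orbit direction. This surgery, its smoothness, and the use of cutoffs near the surgery locus are due to Jiang and Zhang \cite{JZ}. They also propose torus extensions for the remaining dimensions, and point to the mixing of those extensions as the difficulty. We identify the surgered manifold with $\T^3$ by a different argument, based on \cite{HLM}.

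The new part is the analysis. The field is not Anosov, so stochastic stability results such as \cite{DZ} do not apply. The theorem of Tsujii and Zhang \cite{TZ}, used in \cite{JZ}, covers neither the extensions nor the diffusion. We proceed in three steps.

First, we prove a cancellation estimate for the extension. The scheme is that of Dolgopyat \cite{Dol}, and the idea of measuring non-integrability modulo affine functions comes from Tsujii \cite{Tsujii}. Our estimate survives H\"older perturbations of size $\eps$ up to frequency $\eps^{-17/16}$. The exponent must exceed $1$, because the noise is a perturbation of size slightly larger than $\sqrt\kappa$, and frequencies slightly beyond $\kappa^{-1/2}$ have to be controlled. Second, a shadowing argument represents the diffusion as such a perturbation, as long as it keeps away from the surgery locus. Third, we show that from any starting point the diffusion soon enters a long period during which it does keep away.

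Section \ref{subsec:field} defines the field, and Section \ref{subsec:shear} fixes its free parameters. The three steps are completed in Sections \ref{subsec:contraction}, \ref{subsec:noise}--\ref{subsec:memory} and \ref{subsec:escape}, respectively. Section \ref{sec:proofs} deduces the main results.

\section{Preliminaries}

The constants $C,c,\gamma>0$ may change from line to line. Like the constants implicit in $\lesssim$, they depend only on $u$ and on parameters declared fixed, and never on $\kappa$. We put $m=d-3$, write $\Phi_t$ for the flow of $u$, and set
\[
L:=|\log\kappa|,\qquad b:=L\sqrt\kappa\quad(b:=0\text{ if }\kappa=0).
\]
For $\kappa\in(0,1]$ and $t$ in a fixed compact subset of $(0,\infty)$, we have
\begin{equation}\label{eq:smoothing}
\|P_t\psi\|_{L^\infty}\lesssim\kappa^{-d/2}\|\psi\|_{L^1},\qquad\Lip(P_t\psi)\lesssim\kappa^{-1/2}\|\psi\|_{L^\infty},
\end{equation}
and the same bounds hold for $P_t^*$. The first is Nash's estimate. The second is the maximum principle for $|P_t\psi|^2+\kappa t\ee^{-Ct}|\nabla P_t\psi|^2$. In the rest of this section $\kappa$ is small.

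\subsection{The velocity field}\label{subsec:field}

The matrix $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ has orthonormal eigenvectors $\eu,\es$ with eigenvalues $\ee^{\lambda},\ee^{-\lambda}$, where $\lambda>0$. Write $p=p^u\eu+p^s\es$. Then
\begin{equation}\label{eq:dioph}
|k^uk^s|=|k_1^2-k_1k_2-k_2^2|/\sqrt5\ge1/\sqrt5\qquad\forall k\in\Z^2\setminus\{0\}.
\end{equation}
Let $M_0$ be the suspension, with roof $1$ and flow coordinate $\tau$, of $B$ acting on $(\R^2\setminus\Z^2)/\Z^2$. Near the missing orbit we use the coordinates $\tau\in\R/\Z$ and
\[
\pp=R\ee^{\ii\vartheta}:=\ee^{\lambda\tau}p^u+\ii\ee^{-\lambda\tau}p^s.
\]
The invariant volume is $R\dd R\dd\vartheta\dd\tau$, and the flow is $\dot\tau=1$, $\dot R=\lambda R\cos2\vartheta$, $\dot\vartheta=-\lambda\sin2\vartheta$.

It is classical that $M_0$ is the complement of the figure-eight knot in $S^3$. The $\tau$-circles are meridians of the knot, for the following reason. The monodromy of the knot is the product of two Dehn twists supported away from the puncture. It is isotopic to $B$ through maps whose derivatives at the puncture are $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$, $t\in[0,1]$. These matrices, like the powers $B^t$, preserve the positive quadrant. Hence the meridian does not wind relative to the circle $\vartheta=0$.

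By a theorem of Hilden, Lozano and Montesinos \cite{HLM}, \emph{every closed connected orientable three-manifold is a finite cover of $S^3$ branched over the figure-eight knot}. Thus the complement of some link in $\T^3$ is a finite cover of $M_0$, and the meridians of the link are the closed lifts of the $\tau$-circles. This cover is the suspension, with a constant roof $r_0\in\N$, of a lift $A$ of $B^{r_0}$ to a connected finite cover of the punctured torus. We write the latter as $S\setminus Z$, where $S$ is a closed surface and $Z$ is finite. It inherits the flat metric and the directions $\eu,\es$, and $DA=\operatorname{diag}(\Lambda,\Lambda^{-1})$ with $\Lambda=\ee^{\lambda r_0}$.

Let $h=(r,g):S\to[1,\infty)\times\R^m$ be smooth and equal to $(r_0,0)$ near $Z$. It will be chosen in Section \ref{subsec:shear}. Replacing the roof $r_0$ by $r$ changes neither the manifold nor the flow near its ends. In each end, $(\tau,\vartheta)$ is defined modulo a lattice with a basis of the form $(n,0),(j,2\pi k)$. Set
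\[
\sw:=R\exp\Bigl(\frac{2\pi\ii}{n}\Bigl(\tau-\frac{j\vartheta}{2\pi k}\Bigr)\Bigr)\in\mathbb C\setminus\{0\},\qquad\vartheta\in\R/2\pi k\Z.
\]
In these coordinates the volume is a constant multiple of Lebesgue measure, and the flow is
\begin{equation}\label{eq:tube}
\dot\sw=(\lambda\cos2\vartheta+\ii\varpi(\vartheta))\sw,\qquad\dot\vartheta=-\lambda\sin2\vartheta,
\end{equation}
with $\varpi$ smooth and real. Both extend smoothly to $\sw=0$. Adding the circles $\{\sw=0\}$ fills each end along its meridian. The result is homeomorphic to $\T^3$, and therefore diffeomorphic to it \cite{Moise,Munkres}. By Moser's theorem \cite{Moser}, the diffeomorphism can be chosen to send the normalised volume to Lebesgue measure. We obtain a smooth divergence-free field $U$ on $\T^3$ and an invariant link $\cK=\{\sw=0\}$. The zeros of $U$ lie on $\cK$ and are hyperbolic, by \eqref{eq:tube}.

Fix $\alpha_0\in C_c^\infty(0,1)$ with integral one. Define $\bar g\in C^\infty(\T^3;\R^m)$ by $\bar g(p,\tau)=g(p)\alpha_0(\tau)$ for $0\le\tau<r(p)$, and let
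\begin{equation}\label{eq:u}
u(x',y):=(U(x'),\bar g(x')),\qquad(x',y)\in\T^3\times\T^m.
\end{equation}
This field is smooth and divergence-free. Using $y-g(p)\int_0^\tau\alpha_0$ as fibre coordinate, we label the points off $\cK\times\T^m$ by $(p,\tau,y)\in(S\setminus Z)\times\R\times\T^m$ in such a way that
\[
[p,\tau,y]=[Ap,\tau-r(p),y+g(p)],\qquad\Phi_t[p,\tau,y]=[p,\tau+t,y].
\]
Lebesgue measure is a multiple of $\dd p\dd\tau\dd y$. We write $\ds(p)$ for the distance from $p$ to $Z$, and $\ds(x)$ for the distance from $x'$ to $\cK$. The two are comparable when $x=[p,\tau,y]$ with $\tau$ bounded.

\subsection{Choice of the roof and of the shear}\label{subsec:shear}

Let $\delta_tf(q):=f(q+t\eu)-f(q)$, and let $\partial_s$ be the derivative along $\es$. Segments parallel to $\eu$ are called unstable. For a number $t_*>0$ and an unstable segment $[q,q+2t_*\eu]\subset S\setminus Z$, put
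\[
\Gamma(q):=\sum_{j\in\Z}\Lambda^{-j}\delta_{t_*}^2\bigl[(\partial_sh)\circ A^j\bigr](q)\in\R^{1+m}.
\]
The $j$-th term is $O(\Lambda^{-|j|})$, by Taylor's formula if $j<0$. Hence $\Gamma$ is continuous.

\begin{lemma}\label{lem:choice}
One can choose $h$ and $t_*,c_*,l_*>0$ so that the following holds. For every unit vector $\xi\in\R^{1+m}$, every unstable segment of length $l_*$ in $S\setminus Z$ contains a segment $[q,q+2t_*\eu]$ with $|\xi\cdot\Gamma(q)|\ge c_*$.
\end{lemma}

\begin{proof}
Consider the rays leaving $Z$ in the direction $\eu$, parametrised by length. They are disjoint and never return to $Z$, because their slope is irrational. The map $A$ permutes them and multiplies the parameter by $\Lambda$. Choose $t_*$ with $1+(3m+2)t_*<\Lambda$. On one ray, let $q^{(i)}$ be the point with parameter $1+3it_*$, for $0\le i\le m$.

Set $h=(r_0,0)+(h_0,\dots,h_m)$, where $h_i\ge0$ is a bump of small radius around $q^{(i)}$ with $\partial_sh_i(q^{(i)})=1$ and $|\partial_sh_i|\le C$. Let the radius tend to zero. In the series for $\Gamma(q^{(i)})$, the term $j=0$ is eventually the $i$-th basis vector. The terms $j<0$ eventually all vanish, since they only involve a compact union of arcs with parameter less than $1$. Each term $j>0$ eventually vanishes and is uniformly $O(\Lambda^{-j})$. So for a small radius the vectors $\Gamma(q^{(i)})$ form a basis.

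By continuity, for each unit $\xi$ we have $|\xi\cdot\Gamma|\ge c_*$ on one of $m+1$ fixed open sets. The flow along $\eu$ has no saddle connections and so is minimal. Hence every sufficiently long unstable segment meets all these sets.
\end{proof}

From now on $h$ is fixed.

\begin{lemma}\label{lem:osc}
Let $\xi\in\R^{1+m}$ be large and $n\ge2\log|\xi|/\log\Lambda$. Let $I\times J\subset S\setminus Z$ be an open rectangle with coordinates $v$ along $\eu$ and $w$ along $\es$, where $|I|\asymp1$ and $|J|\asymp|\xi|^{-3/4}$. If $H=\sum_{-n\le j<n}h\circ A^j$ and $|f_1|,|f_2|\le1$, then
\[
\left|\fint_{I\times J}f_1(v)f_2(w)\ee^{\ii\xi\cdot H(v,w)}\dd v\dd w\right|\lesssim|\xi|^{-c}.
\]
\end{lemma}

\begin{proof}
For $f$ supported in $I$, the Cauchy--Schwarz inequality applied to the autocorrelation of $f$ gives the usual Gowers norm bound
\[
\Bigl|\int f\Bigr|^4\lesssim\iiint f(v)\overline{f(v+t_1)f(v+t_2)}f(v+t_1+t_2)\dd v\dd t_1\dd t_2.
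\]
By H\"older's inequality in $w$, the fourth power of the quantity to be estimated is therefore bounded by a constant times
\begin{equation}\label{eq:gowers}
\iiint\left|\fint_J\ee^{\ii\xi\cdot\delta_{t_1}\delta_{t_2}H(v,w)}\dd w\right|\dd v\dd t_1\dd t_2,
\end{equation}
where $v,v+t_1,v+t_2,v+t_1+t_2\in I$.

As $w$ ranges over $J$, the function $\partial_w\delta_{t_1}\delta_{t_2}(h\circ A^j)$ varies by $O(\Lambda^{-2j}|J|)$ if $j\ge0$, and by $O(\Lambda^{-|j|}\min\{1,\Lambda^{|j|}|J|\})$ if $j<0$. These bounds sum to $O(|J|^{1/2})$. So the phase in \eqref{eq:gowers} is affine in $w$ up to an error $O(|\xi||J|^{3/2})=O(|\xi|^{-1/8})$. Fix $w_0\in J$ and put
\[
G(v):=|\xi|^{-1}\xi\cdot\partial_wH(v,w_0),\qquad\epsilon:=|\xi|^{-1/8}.
\]
The inner average is $O(\epsilon)$ wherever $|\delta_{t_1}\delta_{t_2}G(v)|>\epsilon$. It remains to show, for fixed $v$, that $Y(t_1,t_2):=\delta_{t_1}\delta_{t_2}G(v)$ satisfies $|Y|\le\epsilon$ only on a set of area $O(\epsilon^c)$.

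The domain of $Y$ is a convex polygon. Let $Q$ be a square inside it, with side $l\in[\epsilon,\epsilon^{1/2}]$. We make two observations.

\emph{(a) We have $\sup_Q|Y|\ge c_1l$.} Choose $i$ with $l_*\le\Lambda^il<\Lambda l_*$. Apply Lemma \ref{lem:choice} to the image under $A^i$ of any interval of length $l$ in $I\times\{w_0\}$. We find $v'$ such that, with $t=\Lambda^{-i}t_*$, the points $v'$ and $v'+2t$ lie in that interval and
\[
|\delta_t^2G(v')|\ge\Lambda^{-i}\bigl(c_*-O(\Lambda^{i-n})\bigr)\gtrsim l.
\]
The claim follows from the identity
\[
Y(t_1+t,t_2+t)-Y(t_1+t,t_2)-Y(t_1,t_2+t)+Y(t_1,t_2)=\delta_t^2G(v+t_1+t_2).
\]

\emph{(b) On $Q$, the function $Y$ is affine up to a remainder of size $O(l)$, which oscillates by $O(lN^{-1/2})$ on any square of side $l/N$.} It is enough to prove the analogue for $G$ on intervals of length $2l$. The $j$-th term of $G$ has $k$-th derivative $O(\Lambda^{(k-1)j})$. Subtract a tangent line from each term with $\Lambda^jl\le1$. The remainders add up to a function of size $O(l)$ with Lipschitz constant $O(1)$. The other terms have total size $O(l)$ and total oscillation $\lesssim\sum_{\Lambda^jl>1}\min\{\Lambda^{-j},l/N\}\lesssim lN^{-1/2}$.

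Now fix $N$ large and cut $Q$ into $N^2$ equal squares. On one of them $|Y|>c_1l/2$ everywhere. Otherwise each contains a point with $|Y|\le c_1l/2$, so the affine part in (b) has slope $O(1)$. Then $\sup_Q|Y|\le c_1l/2+O(lN^{-1/2})$, contradicting (a).

Cover the polygon, up to area $O(\epsilon^{1/2})$, by disjoint squares of side $\epsilon^{1/2}$ contained in it. Subdivide repeatedly until the side is of order $\epsilon$, each time discarding one square out of $N^2$ on which $|Y|>\epsilon$. The remaining area is $O(\epsilon^c)$.
\end{proof}

\subsection{The contraction estimate}\label{subsec:contraction}

The map $A$ is Anosov or pseudo-Anosov. It is mixing for area, and has a Markov partition into rectangles whose interiors avoid $Z$ \cite[Expos\'es 9--10]{FLP}. This codes $A$, with normalised area, by a mixing subshift of finite type $\Sigma$ with a Markov measure.

To include the noise, let $\Omega=C([0,1];\R^d)$ carry Wiener measure. Consider $\Sigma\times\Omega^\Z$, with the product measure $\mu$ and the shift $\sigma$. The coordinate $\sx_j$ of a point $\sx$ consists of a symbol and a path $\omega_j$. The symbols code a point $q\in S$, and we write $q_j=A^jq$.

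For $\theta\in(0,1)$, let $|f|_\theta$ be the best constant in
\[
|f(\sx)-f(\sx')|\le|f|_\theta\,\theta^\ell\quad\text{whenever }\sx_j=\sx_j'\text{ for }|j|<\ell\qquad(\ell\ge0),
\]
and put $\|f\|_\theta=\|f\|_\infty+|f|_\theta$. We fix $\theta=\Lambda^{-1/4}$ and $\theta_1=\sqrt\theta$. Let $\cH^+$ be the space of measurable functions of $(\sx_j)_{j\ge0}$ with $\|f\|_{\theta_1}<\infty$. We write $S_nf=\sum_{0\le j<n}f\circ\sigma^j$.

Sinai's lemma \cite[Proposition 1.2]{PP}, whose proof does not depend on the alphabet, gives a linear decomposition
\[
f=f^++\upsilon-\upsilon\circ\sigma,\qquad f^+\in\cH^+,\qquad\|f^+\|_{\theta_1}+\|\upsilon\|_{\theta_1}\lesssim\|f\|_\theta.
\]
If $f$ does not depend on the noise, neither does $f^+$. Let $\cL$ be the transfer operator of the one-sided shift with respect to $\mu$. For $\hat h=(\hat r,\hat g)$ with values in $\R^{1+m}$, and for $z\in\mathbb C$ and $k\in\Z^m$, define
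\[
\cL_{z,k}f:=\cL\bigl(\ee^{-z\hat r^++\ii k\cdot\hat g^+}f\bigr),\qquad\xi:=(-\im z,k).
\]

\begin{lemma}\label{lem:resolvent}
There are $\eps_0,\gamma_0>0$ with the following property. If $\|\hat h-h\|_\theta\le\eps\le\eps_0$, then in the region $|\re z|\le\gamma_0$, $|\xi|\le\eps^{-17/16}$ we have on $\cH^+$
\[
(\mathrm{Id}-\cL_{z,k})^{-1}f=\mathbf 1_{k=0}\,\frac{\int f\dd\mu}{z\int\hat r\dd\mu}+\mathcal R_{z,k}f,
\]
where $\mathcal R_{z,k}$ is holomorphic in $z$ and has norm $O((1+|\xi|)^2)$.
\end{lemma}

\begin{proof}
For $|\re z|\le1$, the usual comparison of inverse branches gives, with $D_n:=\ee^{Cn|\re z|}$,
\begin{equation}\label{eq:LY}
|\cL_{z,k}^nf|\le D_n\cL^n|f|,\qquad|\cL^n_{z,k}f|_{\theta_1}\le D_n\bigl(C(1+|\xi|)\|f\|_\infty+\theta_1^n|f|_{\theta_1}\bigr).
\end{equation}

We first record a reduction for $\hat h=h$ and $\re z=0$. Freezing the paths $\omega_j$ with $j\ge n$ changes $f$ by at most $\theta_1^n|f|_{\theta_1}$, and $\cL_{z,k}^n$ maps the frozen function to a function of the symbols alone. Together with \eqref{eq:LY}, this shows that exponential decay of the iterates on H\"older functions of the symbols implies exponential decay on $\cH^+$. In particular, since $\Sigma$ is mixing, there is $\theta_2<1$ with
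\begin{equation}\label{eq:gap}
\Bigl\|\cL^nf-\int f\dd\mu\Bigr\|_{\theta_1}\lesssim\theta_2^n\|f\|_{\theta_1}.
\end{equation}

\emph{Large frequencies.} Let $|\xi|$ be large and $n=\lceil C_0\log|\xi|\rceil$, with $C_0$ a large constant. Put $\|f\|_{(\xi)}=\|f\|_\infty+|\xi|^{-1}|f|_{\theta_1}$. We claim that
\begin{equation}\label{eq:L1}
\|\cL_{z,k}^{2n}f\|_{L^1(\mu)}\lesssim D_{2n}|\xi|^{-c}\|f\|_{(\xi)}.
\end{equation}
Assume $\|f\|_{(\xi)}\le1$, and test against a function $f'$ of $(\sx_j)_{j\ge0}$ with $|f'|\le1$. Undoing Sinai's decomposition and shifting by $n$, we must bound
\[
\int(f_-\circ\sigma^{-n})\,\bigl((f_+f')\circ\sigma^n\bigr)\exp\Bigl(\ii\xi\cdot H+\sum_{-n\le j<n}V\circ\sigma^j\Bigr)\dd\mu.
\]
Here $H$ is as in Lemma \ref{lem:osc}, $\|f_\pm\|_{(\xi)}\lesssim1$, and $V=-(\re z)\hat r+\ii\xi\cdot(\hat h-h)$. Note that $\|V\|_\theta\lesssim1+\eps|\xi|\lesssim|\xi|^{1/16}$.

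Condition on all the paths, and on the symbols with index in $[-\ell,0]$, where $\Lambda^\ell\asymp|\xi|^{3/4}$. Then $q$ is uniformly distributed on a rectangle as in Lemma \ref{lem:osc}. The symbols with positive index are functions of $v$, and those with index below $-\ell$ are functions of $w$.

The factor $f'\circ\sigma^n$ depends only on $v$. Up to errors $O(|\xi|\theta_1^n)$, the factor $f_+\circ\sigma^n$ depends only on $v$, and $f_-\circ\sigma^{-n}$ only on $w$. In $V\circ\sigma^j$, freeze $w$ if $j\ge-\ell/2$, and freeze $v$ otherwise. The total change in the exponent is
\[
O(\|V\|_\theta\,\theta^{\ell/2})=O(|\xi|^{1/16-3/32})=O(|\xi|^{-1/32}).
\]
The integrand now has the form in Lemma \ref{lem:osc}, with amplitude $O(D_{2n})$. This proves \eqref{eq:L1}.

Apply $n$ further iterates and use \eqref{eq:gap} with the first bound in \eqref{eq:LY}. This turns \eqref{eq:L1} into a bound in $L^\infty$. Another $n$ iterates and the second bound in \eqref{eq:LY} give
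\[
\|\cL_{z,k}^{4n}f\|_{(\xi)}\le CD_{4n}|\xi|^{-c}\|f\|_{(\xi)}\le\tfrac12\|f\|_{(\xi)},
\]
provided $\gamma_0$ is small and $|\xi|\ge\xi_0$ for a fixed $\xi_0$. The Neumann series gives the required bound in this range.

\emph{Bounded frequencies.} Take first $\hat h=h$, $\re z=0$ and $\xi\ne0$. By \cite[Theorem 4.5]{PP}, the spectral radius on H\"older functions of the symbols is less than one, unless $\ee^{\ii\xi\cdot h^+}$ is a constant times $f\circ\sigma/f$ for a H\"older function $f$ of modulus one. In that case the spectral radius would be one at all integer multiples of $\xi$, which we have just excluded. By the reduction above, $\mathrm{Id}-\cL_{z,k}$ is invertible on $\cH^+$.

For $|\xi|\le\xi_0$, the general operator differs from this one by $O(\eps+|\re z|)$ in norm. By compactness, the inverse stays uniformly bounded when $\xi$ is outside a fixed neighbourhood of $0$ and $\eps_0,\gamma_0$ are small.

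Near $\xi=0$ we have $k=0$. By \eqref{eq:gap} and analytic perturbation theory, uniformly in $\hat h$, the operator $\cL_{z,0}$ has a simple eigenvalue $1-z\int\hat r\dd\mu+O(z^2)$. Its projection is $f\mapsto\int f\dd\mu$ up to $O(z)$, and the rest of the spectrum lies in a fixed smaller disc. This gives the pole.
\end{proof}

We convert this into a renewal estimate by the Laplace transform method of \cite{Pollicott}. For a function $F(\sx,t,y)$ with $(t,y)\in\R\times\T^m$, let $\osc_\zeta F$ be its largest variation when $(t,y)$ moves by at most $\zeta$.

\begin{proposition}\label{prop:renewal}
Fix $C_0,N\ge1$ and let $\|\hat h-h\|_\theta\le\eps\le\eps_0$. Suppose that $\Xi=(\Xi_0,\Xi_1)$ takes values in $\R^{1+m}$, with $\|\Xi\|_\theta\le C_0$. Suppose that $F$ vanishes for $t\notin[0,C_0]$ and that $\sup_{t,y}\|F(\cdot,t,y)\|_\theta\le M$. Set $c_F:=\iiint F\dd\mu\dd t\dd y\big/\int\hat r\dd\mu$. Then, for $T\ge1$ and $\zeta\in(0,\frac12]$ with $\zeta\ge\eps^{41/40}$,
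\begin{multline*}
\left|\sum_{n\ge0}\int f(\sx)\,F\bigl(\sigma^n\sx,\,T-\Xi_0-S_n\hat r,\,\Xi_1+S_n\hat g\bigr)\dd\mu-c_F\int f\dd\mu\right|\\
\lesssim\|f\|_{L^1}\osc_\zeta F+M\|f\|_\theta\bigl(\zeta^{-C}\ee^{-\gamma T}+T\zeta^N\bigr).
\end{multline*}
The exponents $C,\gamma$ do not depend on $C_0,N$.
\end{proposition}

\begin{proof}
Since $\hat r\ge1/2$, boundedly many terms are nonzero at each $\sx$. Mollifying $F$ in $(t,y)$ at scale $\zeta$ therefore costs $O(\|f\|_{L^1}\osc_\zeta F)$, and it preserves $c_F$. After mollification, the transform $\hat F=\iint\ee^{-zt-\ii k\cdot y}F\dd t\dd y$ satisfies
\begin{equation}\label{eq:decay}
\|\hat F(\cdot,z,k)\|_\theta\lesssim_jM(1+\zeta|\xi|)^{-j}\qquad\text{for all }j,\quad|\re z|\le1.
\end{equation}
For a small $\gamma\le\gamma_0$, the sum equals $\sum_k\frac1{2\pi\ii}\int_{\re z=\gamma/T}\ee^{zT}\mathcal J(z,k)\dd z$, where
\[
\mathcal J(z,k):=\sum_{n\ge0}\int f\,\ee^{-z(\Xi_0+S_n\hat r)+\ii k\cdot(\Xi_1+S_n\hat g)}\,\hat F(\sigma^n\sx,z,k)\dd\mu.
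\]
On this line $|\mathcal J|\lesssim T\|f\|_\infty\|\hat F\|_\infty$. By \eqref{eq:decay}, the part where $\max\{|\im z|,|k|\}>\zeta^{-41/40}$ contributes $O(M\|f\|_\theta T\zeta^N)$.

In the remaining part Lemma \ref{lem:resolvent} applies, after decreasing $\eps_0$, because $(41/40)^2<17/16$. Absorb $\Xi$ and Sinai's coboundary into $f$ and $\hat F$, and call the results $f_z$ and $F_z$. This multiplies their $\theta_1$-norms by $O(1+|\xi|)$. Taking successive conditional expectations, write $F_z=\sum_{\ell\ge0}F_{z,\ell}$, where $F_{z,\ell}$ depends on $(\sx_j)_{j\ge-\ell}$ and $\|F_{z,\ell}\|_\infty\lesssim\theta_1^\ell\|F_z\|_{\theta_1}$.

By the Markov property, $\bar f_z:=\E[f_z\mid\sx_j,\ j\ge0]$ belongs to $\cH^+$, with norm $O(\|f_z\|_{\theta_1})$. For fixed $\ell$, the terms with $n\ge\ell$ add up to
\[
\int\bigl((\mathrm{Id}-\cL_{z,k})^{-1}\bar f_z\bigr)\,\ee^{S_\ell(-z\hat r^++\ii k\cdot\hat g^+)}\,F_{z,\ell}\circ\sigma^\ell\dd\mu.
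\]
The terms with $n<\ell$ are entire in $z$, and their sum is $O(\ell D_\ell\theta_1^\ell\|f_z\|_\infty\|F_z\|_{\theta_1})$. For small $\gamma$ the sum over $\ell$ converges in $|\re z|\le\gamma$. So $\mathcal J$ extends to this strip with a single pole, at $(z,k)=(0,0)$, of residue $c_F\int f\dd\mu$. Away from the pole it is $O((1+|\xi|)^4\|f\|_\theta\|\hat F\|_\theta)$.

Move the segment $|\im z|\le\zeta^{-41/40}$ to $\re z=-\gamma$. The new vertical segments contribute $O(M\|f\|_\theta\zeta^{-C}\ee^{-\gamma T})$. By \eqref{eq:decay}, the horizontal ones contribute $O(M\|f\|_\theta\zeta^N)$.
\end{proof}

\subsection{The noisy return map}\label{subsec:noise}

Put $\bar r=1+\max r$. Call $\omega\in\Omega$ \emph{tame} if $\|\omega\|_\infty\le L$; when $\kappa=0$, all paths are tame. A path fails to be tame with probability $O(\kappa^2)$.

Let $\Psi(x,t,\omega)$ be the value at $t'=1$ of the solution of
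\[
x(t')=x+t\int_0^{t'}u(x(t''))\dd t''+\sqrt{2\kappa t}\,\omega(t').
\]
By Brownian scaling, it has the law of $X_t$ started at $x$. It is smooth in $(x,t)$ and commutes with translations in $y$. For tame $\omega$ and $t\in[\frac12,3\bar r]$, Gr\"onwall's lemma gives $\Psi-\Phi_t=O(b)$ in $C^1$ with respect to $(x,t)$.

For $\tau\in[-2\bar r,\frac12]$, tame $\omega$, and $\ds(p)\ge Cb$, we can therefore write
\begin{equation}\label{eq:step}
\Psi\bigl([p,\tau,y],r(p)-\tau,\omega\bigr)=[Ap+E^p,\;E^\tau,\;y+g(p)+E^y],
\end{equation}
where $E=(E^p,E^\tau,E^y)$ depends on $(\omega;p,\tau)$. In the region $\ds(p)\asymp l$, each of the functions $f=E^p/l$, $E^\tau$, $E^y$ satisfies
\begin{equation}\label{eq:Ebound}
|f|+l|\partial_pf|+|\partial_\tau f|\lesssim b/l.
\end{equation}
This is clear away from $\cK$. Near $\cK$, both the flow and the passage from $(p,\tau)$ to $(\sw,\vartheta)$ commute with dilations of $p$ and $\sw$. Hence the flow and the map $(p/l,\tau)\mapsto(\sw/l,\vartheta)$, with its local inverses, have $C^2$ bounds independent of $l$. In the rescaled coordinates $\Psi-\Phi_t=O(b/l)$ in $C^1$, and \eqref{eq:Ebound} follows.

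Let $a$ be a small radius with $b/a$ small. Given $X_0=[p_0,\tau_0,y_0]$ with $\tau_0\in[-2\bar r,\frac12]$, we sample the diffusion at the stopping times
\[
T_0=0,\qquad T_{j+1}=T_j+r(p_j)-\tau_j,
\]
where $X_{T_j}=[p_j,\tau_j,y_j]$ is given by \eqref{eq:step}. The rescaled Brownian increments $\omega_j$ on $[T_j,T_{j+1}]$ are independent Wiener paths. We \emph{stop} this chain at the first $j$ for which $\ds(p_j)<2a$ or $\omega_j$ is not tame. Later $\omega_j$ are taken to be independent copies.

Let $\chi(p)$ be a smooth cutoff with values in $[0,1]$, equal to $0$ for $\ds\le a$ and to $1$ for $\ds\ge2a$, with $|\nabla\chi|\lesssim1/a$. Multiply $E$ by $\chi$ and by the indicator of tame paths, keeping the same name. This does not affect the chain before it stops. For displacements of $(p,\tau)$ we use the norm
\[
|e|_a:=\max\{|e^u|,|e^s|,a|e^\tau|\},\qquad e=(e^p,e^\tau)=(e^u,e^s,e^\tau).
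\]
By \eqref{eq:Ebound}, with $\nu:=Cb/a$, the pair $(E^p,E^\tau)$ is bounded by $\nu a$ and is $\nu$-Lipschitz in this norm. Also, $E^y$ is bounded by $\nu$ and is $(\nu/a)$-Lipschitz. A function that is constant on $\{\ds\le a\}$ can be evaluated unambiguously at $q+e^p$ when $|e^p|<a/2$: if $\ds(q)\le a/2$, we assign it that constant.

For $\sx\in\Sigma\times\Omega^\Z$, consider the shadowing equation
\begin{equation}\label{eq:shadow}
e_{j+1}=\mathsf De_j+(E^p,E^\tau)(\omega_j;q_j+e_j^p,e_j^\tau),\qquad\mathsf D=\operatorname{diag}(\Lambda,\Lambda^{-1},0).
\end{equation}

\begin{lemma}\label{lem:shadow}
Let $\nu$ be small. Equation \eqref{eq:shadow} has a unique solution $e$ on $\Z$ with $|e_j|_a\lesssim\nu a$. For $n\in\N\cup\{\infty\}$, it has a unique solution $e^{(n)}$ on $[0,n]$ such that $e_0^s=0$, $e^\tau_0=\tau_0$, $e_n^u=0$ if $n<\infty$, and the same bound holds except for the component $e_0^\tau$. Moreover:
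\begin{enumerate}
\item If $\sx_i=\sx_i'$ for $|i-j|<\ell$, then $|e_j(\sx)-e_j(\sx')|_a\lesssim\nu\theta^{2\ell}$, and likewise for $e_j^{(\infty)}$.
\item We have $|e_j^{(n)}-e_j^{(\infty)}|_a\lesssim\nu\theta^{2(n-j)}$, and $|e_j^{(\infty)}-e_j|_a\lesssim\nu\theta^{2j}$ for $j\ge1$.
\item If $n\nu$ is small, then for fixed paths the map $q\mapsto p(q):=q+e_0^{(n),u}\eu$ sends area to a measure with density $1+O(n\nu)$.
\item If the chain starts at $(p(q),\tau_0)$ and has not stopped before step $j\le n$, then $(p_j,\tau_j)=(q_j+e_j^{(n),p},e_j^{(n),\tau})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve for the unstable component backwards in time, and for the other two forwards. Then \eqref{eq:shadow} becomes a fixed point equation in which the forcing at time $i$ affects $e_j$ with weight $O(\Lambda^{-|i-j|})$. The forcing is bounded by $\nu a$ and is $\nu$-Lipschitz, so the contraction principle gives existence and uniqueness.

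For (1), put $Y=\sup_i\theta^{2|i-j|}|e_i(\sx)-e_i(\sx')|_a$, and recall that $\theta^2=\Lambda^{-1/2}$. Inside the window the paths agree and $|q_i-q_i'|\lesssim\Lambda^{|i-j|-\ell}$. Outside it the forcings differ by at most $2\nu a$. Hence $Y\lesssim\nu Y+\nu\theta^{2\ell}$, which proves (1). The same weighted estimate proves (2), where the two problems differ only at index $n$, respectively at index $0$.

For (3), move $q$ at unit speed along an unstable leaf that avoids $Z$. Let $V_j$ be the derivative of $(q_j+e_j^{(n),p},e_j^{(n),\tau})$. Then
\[
V_{j+1}=(\mathsf D+O(\nu))V_j,\qquad V_0=(V_0^u,0,0),\qquad V_n^u=\Lambda^n.
\]
The cone $\{|V|_a=|V^u|\}$ is preserved, and in it $V_{j+1}^u=\Lambda(1+O(\nu))V_j^u$. Thus $V_0^u=1+O(n\nu)$. So $q\mapsto p(q)$ is a diffeomorphism of almost every leaf, with bounded displacement and derivative $1+O(n\nu)$. Since translation along $\eu$ preserves area, (3) follows.

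Finally, (4) follows from \eqref{eq:step} by induction. Indeed, before the chain stops, all displacements are much smaller than the distance to $Z$, so $A(q_i+e_i^p)=q_{i+1}+DA\,e_i^p$.
\end{proof}

Using the solution $e$ on $\Z$, we define
\begin{equation}\label{eq:hhat}
\hat r:=r(q+e_0^p)-e_0^\tau,\qquad\hat g:=g(q+e_0^p)+E^y(\omega_0;q+e_0^p,e_0^\tau).
\end{equation}
Lemma \ref{lem:shadow}(1) gives $\|\hat h-h\|_\theta\le\eps:=Cb/a^2$.

\subsection{Loss of memory away from the link}\label{subsec:memory}

For a probability density $\varphi$, let
\[
\beta(\varphi):=\Pb\bigl(\ds(X_t)\le Ca\text{ for some }t\in[0,T]\bigr),\qquad X_0\sim\varphi,
\]
with $C$ so large that $\ds(p_j)<2a$ implies $\ds(X_{T_j})\le Ca$. Lebesgue measure is stationary and $\cK$ is invariant. Looking at integer times and tame increments, we find
\begin{equation}\label{eq:beta}
\beta(\varphi)\lesssim\|\varphi\|_\infty T(a^2+\kappa)\qquad(T\ge1).
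\end{equation}

\begin{proposition}\label{prop:memory}
Fix $N$. Let $T\ge4\bar r$, let $a$ be small, and assume that $T\eps$ is small, where $\eps=Cb/a^2$. Let $\zeta\in(0,\frac12]$ satisfy $\zeta\ge\eps^{41/40}$. Suppose that $\varphi$ is a probability density with $\|\varphi\|_\infty+\Lip\varphi\le M$. Suppose that $|\psi|\le1$ and $\Lip(P_t\psi)\le M'$ for $t\in[1,4\bar r]$, where $M'\ge1$. Then
\[
\left|\int\varphi P_T\psi-\int\psi\right|\lesssim\beta(\varphi)+T(a^2+\eps)+M'\bigl(\zeta+\sqrt{\kappa\zeta}\bigr)+\frac{MM'}{a^2}\bigl(\zeta^{-C}\ee^{-\gamma T}+T\zeta^N\bigr),
\]
with $C,\gamma$ independent of $N$.
\end{proposition}

\begin{proof}
We prove the estimate with $\int\psi$ replaced by a number that does not depend on $\varphi$. Applying it also to $\varphi=1$, and using \eqref{eq:beta}, then gives the statement.

\emph{Step 1: passing to the chain.} Let $\alpha$ be smooth and nondecreasing, with $\alpha(t)=0$ for $t\le1$ and $\alpha(t)=1$ for $t\ge2$. The function
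\[
\Theta(p,\tau):=\alpha(\tau+\bar r+1)-\alpha(\tau-r(p)+\bar r+1)
\]
is nonnegative and supported in $-\bar r\le\tau\le0$. It sums to one over the labels of any given point. We may therefore draw $(p_0,\tau_0,y_0)$ with density proportional to $\Theta\varphi$. For fixed $(\tau_0,y_0)$, put
\[
\varphi_0(p):=c_0\chi(p)\Theta(p,\tau_0)\varphi([p,\tau_0,y_0]),
\]
where $c_0$ is the normalising constant of the volume. This function has Lipschitz norm $O(M/a)$, and its integral over all three variables is $1-O(\beta(\varphi))$.

The chain stops before time $T$ with probability $O(\beta(\varphi)+T\kappa)$. Otherwise the weights $\alpha(T-T_n)-\alpha(T-T_{n+1})$, $n\ge0$, sum to one. The $n$-th weight is known at time $T_n$, and it vanishes unless $T-T_n\in[1,4\bar r]$. In particular, only indices with $T\lesssim n+1$ and $n\le2T$ occur. By the strong Markov property, $\int\varphi P_T\psi$ equals, up to $O(\beta(\varphi)+T\kappa)$, the expectation of
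\begin{equation}\label{eq:Y}
Y:=\sum_n\bigl[\alpha(T-T_n)-\alpha(T-T_{n+1})\bigr]\chi(p_n)\,P_{T-T_n}\psi([p_n,\tau_n,y_n]).
\end{equation}

\emph{Step 2: shadowing.} Let $n_*=\lceil4T\rceil$, and change variables $p_0=p(q)$ using Lemma \ref{lem:shadow}(3) with $n=n_*$. Redefine the quantities in \eqref{eq:Y}, for every $\sx$, by
\[
(p_j,\tau_j)=(q_j+e_j^{(n_*),p},e_j^{(n_*),\tau}),\qquad(T_n,y_n)=(0,y_0)+\sum_{j<n}h_j,
\]
where $h_j:=\bigl(r(p_j)-\tau_j,\;g(p_j)+E^y(\omega_j;p_j,\tau_j)\bigr)$. We still have $|Y|\le1$. By Lemma \ref{lem:shadow}(4), the value of $Y$ is unchanged unless the chain stops before time $T$. Hence
\begin{equation}\label{eq:model}
\int\varphi P_T\psi=\iiint\varphi_0(p(q))\,Y\dd\mu\dd\tau_0\dd y_0+O(\beta(\varphi)+T\eps).
\end{equation}

\emph{Step 3: passing to the stationary solution.} For $1\le t\le t'\le4\bar r$, the Markov property gives
\[
\|P_{t'}\psi-P_t\psi\|_\infty\lesssim M'\bigl(t'-t+\sqrt{\kappa(t'-t)}\bigr).
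\]
Define
\[
F(\sx,t,y):=\bigl[\alpha(t)-\alpha(t-\hat r)\bigr]\chi(q+e_0^p)\,P_t\psi([q+e_0^p,e_0^\tau,y]).
\]
Then $\|F(\cdot,t,y)\|_\theta\lesssim M'/a$ and $\osc_\zeta F\lesssim M'(\zeta+\sqrt{\kappa\zeta})$.

In \eqref{eq:model}, replace $e^{(n_*)}$ by $e^{(\infty)}$. By Lemma \ref{lem:shadow}(2), this costs $O(MM'a^{-2}\ee^{-\gamma T})$, since only indices up to $2T$ matter. With $h_j$ now computed from $e^{(\infty)}$, set
\[
f:=\varphi_0(q+e_0^{(\infty),p}),\qquad\Xi:=(0,y_0)+\sum_{j\ge0}(h_j-\hat h\circ\sigma^j),
\]
where $y_0$ is lifted to $[0,2\pi)^m$. Lemma \ref{lem:shadow}(1) gives $\|f\|_\theta\lesssim M/a$. The $j$-th term of the series is $O(\theta^{2j})$. It changes by $O(\theta^{2(\ell-j)})$ between points that agree for $|i|<\ell$. Thus $\|\Xi\|_\theta\lesssim1$ and
\[
(T_n,y_n)=\Xi+S_n\hat h+O(\theta^{2n}).
\]
Since only $n+1\gtrsim T$ matters, we may drop this error, and replace $e_n^{(\infty)}$ by $e_n$, at the same cost as before.

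The integral over $\mu$ in \eqref{eq:model} has now become the sum in Proposition \ref{prop:renewal}. Moreover, Lemma \ref{lem:shadow}(2)--(3) gives
\[
\iiint f\dd\mu\dd\tau_0\dd y_0=1+O\bigl(\beta(\varphi)+T\eps+Ma^{-1}\ee^{-\gamma T}\bigr).
\]
Proposition \ref{prop:renewal} yields the desired estimate with $c_F$ in place of $\int\psi$. The number $c_F$ is bounded and does not depend on $\varphi$, $\tau_0$ or $y_0$.
\end{proof}

\subsection{Escape from the link}\label{subsec:escape}

To use Proposition \ref{prop:memory} for arbitrary initial points, we must show that the noise cannot keep bringing a trajectory back to $\cK$.

\begin{proposition}\label{prop:escape}
Fix $\eta\in(0,\frac14]$ and $C_1\ge1$. There is $C_2$ such that, for all small $\kappa>0$ and every initial point, some stopping time $\mathfrak t\le C_2L$ satisfies
\[
\Pb\bigl(\ds(X_t)\le\kappa^\eta\text{ for some }t\in[\mathfrak t,\mathfrak t+C_1L]\bigr)\lesssim\kappa^{\eta/2}.
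\]
\end{proposition}

\begin{proof}
Only the component in $\T^3$ matters. It is itself a diffusion with drift $U$, so \eqref{eq:smoothing} bounds its density at time $1$ by $C\kappa^{-3/2}$. We use only $O(L)$ Brownian increments, and we discard the event, of probability $O(\kappa)$, that one of them is not tame. Let $\cN$ be a small fixed tubular neighbourhood of $\cK$.

\emph{Step 1: from any point, $X_i\notin\cN$ for some integer $i\le CL$, with probability $1-O(\kappa)$.}
Given tame increments, the time-one maps of the stochastic flow preserve volume and are $O(b)$-close in $C^1$ to the time-one map of $U$. Each zero of $U$ is hyperbolic. It therefore has a neighbourhood in which these maps preserve and expand an unstable cone.

Consider the points that stay in this neighbourhood for $n$ steps. They meet each affine subspace parallel to the unstable subspace in a set of diameter $O(\ee^{-cn})$. Hence they have volume $O(\ee^{-cn})$.

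Inside $\cN$, the angle $\vartheta$ follows $\dot\vartheta=-\lambda\sin2\vartheta$ up to an error $O(b)$ per step. It can pass from a repelling zero to an attracting one at most once, and this takes a bounded time. So an orbit that stays in $\cN$ for $n$ steps spends $(n-C)/2$ consecutive steps in one of the above neighbourhoods. By volume preservation and the density bound, this has probability $O(\kappa^{-3/2}n\ee^{-cn})$. This is $O(\kappa)$ for $n=\lceil CL\rceil$.

\emph{Step 2: an attempt.} Start outside $\cN$, wait for one unit of time, and then run the chain with $a=\kappa^{2/5}$. The pair $(p_0,\tau_0)$ lies in a fixed box of side $O(b)$, at distance $\gtrsim1$ from $Z$. Its law is bounded by $C\kappa^{-3/2}b^3=CL^3$ times the uniform distribution on that box.

Apply Lemma \ref{lem:shadow}(3)--(4) with a horizon $n=O(L)$, which is allowed since $\nu\lesssim L\kappa^{1/10}$. The shadowing point $q$ lies in a square $Q$ of side $\asymp b$. For $j\le n$ and $a'\ge2a$, we obtain
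\begin{equation}\label{eq:hit}
\Pb\bigl(\text{no stop before step }j,\ \ds(p_j)\le a'\bigr)\lesssim L^3\,\frac{|\{q\in Q:\ds(A^jq)\le2a'\}|}{|Q|}\lesssim L^3a'\Bigl(1+\frac1{\Lambda^jb}\Bigr).
\end{equation}
The last bound holds because an unstable segment of length $l$ has length $O(a'(1+l))$ within distance $2a'$ of $Z$.

Let $n_1=O(L)$ be the first integer with $\Lambda^{n_1}b\ge1$. Call the attempt \emph{successful} if the chain does not stop before step $n_1$. Take $a'=C\kappa^\eta$, and sum \eqref{eq:hit} over the first index $j\in[n_1,n_1+2C_1L]$ with $\ds(p_j)\le a'$. Between two sampling times, $\ds(X_t)+b$ changes by a bounded factor. Therefore the probability that the attempt succeeds, and yet $\ds(X_t)\le\kappa^\eta$ at some time in $[T_{n_1},T_{n_1}+C_1L]$, is $O(L^4\kappa^\eta)$.

\emph{Step 3: a second attempt rarely fails.} If the attempt fails, then at the stopping step $\ds(X)\lesssim a$. From that time, proceed in unit steps until the trajectory is outside $\cN$, as in Step 1. The function $\pp=|\sw|\ee^{\ii\vartheta}$ is Lipschitz, so each step multiplies $\im\pp$ by $\ee^{-\lambda}$ and adds $O(b)$. Hence, on exit, $|\im\pp|\lesssim a$ and $|\pp|\asymp1$.

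Make a second attempt from this point. Its square $Q$ projects, modulo $\Z^2$, into a region $\{c\le|q^u|\le C,\ |q^s|\le Ca\}$. If $\ds(A^jq)\le4a$ for some $q\in Q$, there is a nonzero $k\in\Z^2$ with $|k^u|\lesssim\Lambda^j$ and $|k^s|\lesssim a$. By \eqref{eq:dioph}, this forces $\Lambda^j\gtrsim1/a$. Using \eqref{eq:hit} with $a'=2a$ for those $j$ only, we see that the second attempt fails with probability
\[
O\bigl(L^4a(1+a/b)\bigr)=O(L^4\kappa^{3/10}).
\]

Finally, leave $\cN$ by Step 1 and make at most two attempts as described. Let $\mathfrak t$ be the time at which the first successful one ends. If none has ended by time $C_2L$, with $C_2$ large, set $\mathfrak t=C_2L$. The probabilities above add up to $O(L^4\kappa^\eta)$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Let $u$ be the field \eqref{eq:u}, and let $\kappa_0$ be small. For $\kappa\in[\kappa_0,1]$, the estimate follows from \eqref{eq:poincare}. Assume from now on that $\kappa\le\kappa_0$.

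\emph{Long times.} Let $\kappa>0$ and choose
\[
\eta=10^{-3},\qquad a=\kappa^{2\eta},\qquad\zeta=\kappa^{1/2+\eta},\qquad T=C_1L.
\]
Then $\eps\le\kappa^{1/2-5\eta}$. Since $\frac{41}{40}(\frac12-5\eta)>\frac12+\eta$, we have $\zeta\ge\eps^{41/40}$.

Let $|\psi|\le1$, and let $\varphi$ be the density of $X_1$ started from a point $x$. By \eqref{eq:smoothing}, Proposition \ref{prop:memory} applies with $M\asymp\kappa^{-(d+1)/2}$ and $M'\asymp\kappa^{-1/2}$. In particular, $M'(\zeta+\sqrt{\kappa\zeta})\lesssim\kappa^\eta$. Fix $N$ and $C_1$ so large that the last term in that proposition is also $O(\kappa^\eta)$. This gives
\[
\left|P_{T+1}\psi(x)-\int\psi\right|\lesssim\Pb_x\bigl(\ds(X_t)\le\kappa^\eta\text{ for some }t\le T+1\bigr)+\kappa^\eta,
\]
uniformly in $x$ and $\psi$.

Take $\mathfrak t\le C_2L$ from Proposition \ref{prop:escape}, with $C_1+1$ in place of $C_1$. Put $T_*=C_3L$, where $C_3=C_1+C_2+1$. Apply the last bound at the point $X_{\mathfrak t}$ to the function $P_{T_*-\mathfrak t-T-1}\psi$. The strong Markov property yields, for small $\kappa_0$,
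\[
\Bigl\|P_{T_*}\psi-\int\psi\Bigr\|_{L^\infty}\le\kappa^{\eta/3}\|\psi\|_{L^\infty}.
\]
We iterate this estimate. Since $\lfloor t/T_*\rfloor\ge t/(2T_*)$ for $t\ge T_*$, we get
\begin{equation}\label{eq:long}
\Bigl\|P_t\psi-\int\psi\Bigr\|_{L^\infty}\le\ee^{-\gamma_1t}\|\psi\|_{L^\infty}\qquad\forall t\ge C_3L,\qquad\gamma_1:=\frac{\eta}{6C_3}.
\end{equation}

\emph{Short times.} Let $4\bar r\le T\le C_3L$, with no upper restriction if $\kappa=0$. Let $\varphi,\psi$ be mean-free and bounded by $1$, with Lipschitz constants at most $1$. Apply Proposition \ref{prop:memory} to the density $1+\varphi$, with $M,M'\lesssim1$, $N=3$ and
\[
a=\zeta=a_0\ee^{-c_2T}.
\]
Here $a_0$ is a small constant and $c_2\le1/(20C_3)$. Then $\eps\le\kappa^{1/3}\le\ee^{-T/(3C_3)}$, the product $T\eps$ is small, and $\zeta\ge\eps$. If $c_2$ is small enough, the proposition and \eqref{eq:beta} show that every error term is $O(\ee^{-\gamma T})$.

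\emph{Conclusion.} Bounded times are trivial. We have therefore proved \eqref{eq:main} for all $t\ge0$, with Lipschitz norms on the right. By Sobolev embedding, it holds for $s=s_0:=d/2+2$, and so for all larger $s$. For $0<s<s_0$, interpolate between the bounds for $P_t:H^{s_0}\to H^{-s_0}$ and $P_t:L^2\to L^2$ on mean-free functions. This gives the rate $\gamma s/s_0$.

It remains to remove the zeros when $d\ge4$. Add to $u$ the unit vector in the direction $x_d$. Since $u$ does not depend on $x_d$, each solution is merely translated at time $t$, and no norm changes. The new field has no zeros, because $U$ vanishes only on $\cK$, where $\bar g=0$. \qed

\begin{remark}
For $\kappa=0$, the proof uses nothing about $\T^3$ beyond the theorem of \cite{HLM}. Hence, for every closed connected orientable three-manifold $\mathcal M$ and every $m\ge0$, the product $\mathcal M\times\T^m$ carries a smooth volume-preserving flow with exponential decay of correlations for Lipschitz observables.
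\end{remark}

\subsection{Proof of Corollary \ref{cor:diss}}

For $\kappa\in[\kappa_0,1]$, both claims follow from \eqref{eq:poincare} and \eqref{eq:smoothing}. For $\kappa\le\kappa_0$, the dual form of \eqref{eq:long} reads
\[
\|\rho(t)\|_{L^1}\le\ee^{-\gamma_1t}\|\rho_0\|_{L^1}\qquad\forall t\ge C_3L.
\]
One more unit of time and \eqref{eq:smoothing} give $\|\rho(t+1)\|_{L^\infty}\lesssim\kappa^{-d/2}\ee^{-\gamma_1t}\|\rho_0\|_{L^1}$. Once $t\ge dL/\gamma_1$, we have $\kappa^{-d/2}\le\ee^{\gamma_1t/2}$. This proves \eqref{eq:diss}.

For $1\le t\le C(1+L)$, the maximum principle and \eqref{eq:smoothing} give $\|\rho(t)\|_{L^\infty}\lesssim\kappa^{-d/2}\|\rho_0\|_{L^1}$. In this range $\ee^{\epsilon t/C}\le\ee^\epsilon\kappa^{-\epsilon}$. The second claim follows with $\gamma_\epsilon=\min\{\gamma,\epsilon/C\}$. \qed

\end{document}
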